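\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Li}{\operatorname{Li}}

\begin{document}

\title[Spherical tetrahedra and Hilbert irreducibility]{Volumes of spherical tetrahedra and Hilbert irreducibility for periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $\tau$ be a geodesic tetrahedron in the unit sphere $S^3$. Its edge lengths, dihedral angles and volume make up the phase in the asymptotic formula of Taylor and Woodward for the quantum $6j$ symbol \cite{tw6j}. In \cite{tw} the same authors insert this formula into the Turaev--Viro state sum. At a stationary point the tetrahedra fit together to give a flat $SO(4)$ connection, and their signed volumes add up to a difference of Chern--Simons invariants. It is an old problem to decide what kind of numbers such volumes are, and whether they satisfy relations other than those given by cutting and pasting. Versions of it go back to Schl\"afli and to Cheeger and Simons \cite{cs}; see \cite{ne,kr}.

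As a function of the Gram matrix, the volume satisfies differential equations of the same kind as periods of algebraic varieties and Siegel's $G$-functions \cite{si}. Relations among such functions can be found by differential algebra. The difficulty is to pass from functions to values. For $E$-functions this is done by the Siegel--Shidlovskii theorem, which in the form due to Beukers \cite{be} lifts every relation among the values at a nonzero, nonsingular algebraic point to a relation among the functions. For $G$-functions the lifting can fail. The general theorems of Galochkin \cite{ga}, Bombieri \cite{bo}, the Chudnovskys \cite{ch} and Andr\'e \cite{an} give independence at fractions $a/q$ with $q$ larger than a power of $|a|$, a set of density zero. For example, a recent result of Tan and Zhang \cite{tz} is that $\Li_2(a/q)$ is irrational if $q>(4e^4/27)a^3>0$. Away from the origin there are results on linear relations among periods of curves \cite{hw}, on particular constants \cite{cdt}, and on the span of a growing sequence of values \cite{fr}. The work closest to ours is that of Nagata \cite{na}, who bounded the number of rational points at which a whole solution vector is proportional to a rational vector.

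In this paper we prove that relations of bounded degree lift at \emph{almost all} rational points (Theorem \ref{main}). More precisely, take finitely many functions of this kind in $m$ variables, and a degree $\delta$. At all but $O(q^{m-\eta})$ of the points with denominator $q$ in a compact set, where $\eta>0$, every rational polynomial relation of degree at most $\delta$ among the values comes from a relation among the functions. No bound is placed on the coefficients of the relation. For algebraic functions this is Hilbert's irreducibility theorem. It also shows that every transcendental $G$-function is irrational at almost all rational points. As far as we know, this had not been proved for a positive proportion of points even for the dilogarithm.

We then return to tetrahedra. For almost all rational Gram matrices, the lengths, the angles, the volume and $\pi$ satisfy no relation of degree at most $\delta$ (Theorem \ref{tetra}). For almost all rational positions of the vertices of a triangulated three-manifold, the Chern--Simons sum of \cite{tw} is the only rational combination of the volumes, up to scale, that can lie in $\pi^2\Q$ (Theorem \ref{manifold}). For almost all rational configurations in $S^3$, every rational linear relation among the volumes follows from the five-term identities behind the Pachner moves (Section \ref{sphere}). We do not prove that any value is transcendental; the limits of the method are discussed in the last section.

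The proof shows that many exceptional points cannot lie close together. This strategy is taken from D\"orge's proof of Hilbert's theorem \cite{do}; compare also Bombieri and Pila \cite{bp}, and D\`ebes \cite{de} for the link between Hilbert's theorem and $G$-functions. The arguments of D\"orge and Bombieri--Pila need control of the heights of the values. We replace that control by Siegel's method of auxiliary linear forms, applied at all the points at once.

\section{Functions of $G$-type}

Let $U\subset\C^m$ be a connected open set with coordinates $z=(z_1,\dots,z_m)$. For a multi-index $\alpha$ write $\partial^{[\alpha]}=\partial^\alpha/\alpha!$. Let $\cO\subset\Q(z)$ be the ring of fractions $g/h$, where $g,h\in\Z[z]$ and the coefficients of $h$ have no common factor. This ring is noetherian, is preserved by every $\partial^{[\alpha]}$, and contains a positive integer multiple of every element of $\Q(z)$. By Gauss's lemma
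\begin{equation}\label{gauss}
\cO\cap\Q[z]=\Z[z].
\end{equation}

By a \emph{differential module} we mean a finite-dimensional $\Q(z)$-vector space $M$ of meromorphic functions on $U$ that is closed under partial derivatives. A basis, written as a column vector $f=(f_1,\dots,f_n)^t$, satisfies $\partial^{[\alpha]}f=A_\alpha f$ for unique matrices $A_\alpha$ over $\Q(z)$. By uniqueness the system
\begin{equation}\label{system}
\partial_i y=A_{e_i}y,\qquad i=1,\dots,m,
\end{equation}
is integrable, and each of its solutions satisfies $\partial^{[\alpha]}y=A_\alpha y$. A \emph{lattice} in $M$ is a finitely generated $\cO$-submodule that spans $M$.

\begin{definition}
A differential module $M$ is \emph{of $G$-type} if
\begin{enumerate}
\item[(G)] there are a lattice $L$, a constant $C$ and positive integers $d_T\le C^T$, for $T\ge1$, such that $d_T\,\partial^{[\alpha]}L\subset L$ whenever $|\alpha|\le T$;
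\item[(R)] the system \eqref{system} has regular singularities, including at infinity.
\end{enumerate}
A function is of $G$-type if it lies in such a module.
\end{definition}

Condition (G) is Galochkin's condition. Any two lattices contain positive integer multiples of each other, so it holds for all lattices if it holds for one. About (R) we use the following results of Deligne \cite[Ch.~II]{dl}. Regularity holds for finite extensions of $\Q(z)$, and is preserved by submodules, quotients, tensor products and extensions. If a regular system has no poles on a Zariski open set $X\subset\C^m$, then every monodromy-invariant space of solutions spans an algebraic subbundle of $X\times\C^n$.

\begin{theorem}\label{closure}
\begin{enumerate}
\item A submodule of a module of $G$-type is of $G$-type. So are the sum and the product of two such modules. The functions of $G$-type form a $\C$-algebra.
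\item Meromorphic functions algebraic over $\Q(z)$ are of $G$-type.
\item If all the $\partial_i g$ are of $G$-type, then so is $g$.
\item \emph{(Chudnovsky and Katz; see \cite{ch,dgs})} Let $m=1$, and let $\sum a_kz^k\in\Q[[z]]$ be a $G$-function. That is, it satisfies a linear differential equation over $\Q(z)$, and $|a_k|$ and the common denominator of $a_0,\dots,a_k$ grow at most exponentially. Then all solutions of its minimal equation are of $G$-type.
\item \emph{(Andr\'e \cite[Ch.~V]{an})} The periods of a smooth projective family defined over an open subset of the affine line over $\Q$ are of $G$-type.
\end{enumerate}
\end{theorem}

\begin{proof}
Only (G) in the first three parts needs proof. In (1) use the lattices $L\cap M'$, $L+L'$ and $LL'$, with the integers $d_Td_T'$ in the last two cases. For a constant $w\in\C$ use $\cO w$.

Part (2) is Eisenstein's theorem. Multiply the function $g$ by a positive integer so that its monic minimal polynomial $\Phi$ has coefficients in $\cO$. Put $L=\cO[g]$ and choose a positive integer $N$ with $N/\Phi'(g)\in L$. Differentiating $\Phi(g)=0$ gives $N\partial_iL\subset L$, so that $\alpha!\,N^{|\alpha|}\partial^{[\alpha]}L\subset L$. Applying $\partial^{[\alpha]}$ to the same equation gives $\partial^{[\alpha]}L\subset L[1/N]$ by induction. No prime divides $\alpha!$ more than $|\alpha|$ times, so we may take $d_T=N^{2T}$.

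In (3) choose a lattice $L$, in a module of $G$-type, containing all the $\partial_ig$. If $\alpha_i>0$ then $\partial^{[\alpha]}g=\alpha_i^{-1}\partial^{[\alpha-e_i]}\partial_ig$. Hence $L+\cO g$ satisfies (G) with the integers $d_T\operatorname{lcm}(1,\dots,T)$, which grow at most exponentially.
\end{proof}

\section{Spherical simplices}

We collect here the facts from geometry and differential algebra needed in Section \ref{appl}. A non-degenerate spherical simplex with edge lengths $l_{ab}$ is determined by its Gram matrix $(\cos l_{ab})$, which can be any positive definite symmetric matrix with unit diagonal. Its lengths, interior dihedral angles and volume are real analytic functions of this matrix, and the cosines of the angles are algebraic functions of it.

\begin{theorem}\label{facts}
\begin{enumerate}
\item \emph{(Schl\"afli; see \cite{mi})} For a spherical simplex of dimension $k\ge2$,
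\[(k-1)\,d\vol=\sum_\sigma\vol(\sigma)\,d\theta_\sigma,\]
where $\sigma$ runs over the faces of codimension two and $\theta_\sigma$ is the interior angle at $\sigma$.
\item \emph{(Ostrowski, Kolchin \cite{ko})} Let $F\supset\C$ be a field of meromorphic functions on $U$ closed under partial derivatives. Suppose that meromorphic functions $g_1,\dots,g_k$ have all their first derivatives in $F$ and are algebraically dependent over $F$. Then a nontrivial $\C$-linear combination of them lies in $F$.
\item If a $\C$-linear combination of logarithms of algebraic functions is algebraic, then it is constant.
\end{enumerate}
\end{theorem}

For (3), restrict to a general line. On a compact Riemann surface a combination of logarithmic differentials has at most simple poles, while the differential of a nonconstant meromorphic function has a multiple pole.

\begin{corollary}\label{volG}
Suppose that the Gram matrix of a non-degenerate spherical simplex depends analytically on $z$ near a point of $\R^m$, and that its entries are algebraic over $\Q(z)$. Then the lengths, angles and volume are of $G$-type on a complex neighborhood of that point.
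\end{corollary}

\begin{proof}
The lengths and angles have algebraic derivatives, so Theorem \ref{closure} applies to them. For the volume use Schl\"afli's formula and induction on the dimension.
\end{proof}

\section{A gap principle}\label{gapsec}

In this section $M$ is a module of $G$-type of dimension $n$, with a basis $f$ holomorphic on $U$, and $B\subset U\cap\R^m$ is compact. Choose a nonzero $Q\in\Z[z]$ such that the matrices $QA_{e_i}$ have entries in $\Z[z]$, and put $X=\{Q\neq0\}\subset\C^m$. By a \emph{line} we mean a complex line parallel to the first coordinate axis.

Let $x\in B\cap X$ be a rational point and $\ell$ the line through it. We call $x$ \emph{exceptional} if there is a row vector $\lambda\in\Q^n$ such that
\[\lambda f(x)=0,\qquad \lambda y(x)\ne0,\]
for some solution $y$ obtained by continuing $f$ around a loop in $\ell\cap X$.

\begin{theorem}\label{gap}
Let $\eta=1/(8n^3)$. There are constants $K$ and $c>0$ such that, for all large integers $q$, a segment of length $cq^{\eta-1}$ parallel to the first axis contains fewer than $K$ exceptional points of $q^{-1}\Z^m$.
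\end{theorem}

If $n=1$ then $f$ has no zeros in $U\cap X$ and there are no exceptional points. We assume $n\ge2$ and divide the argument into four lemmas. Write $A_t=A_{te_1}$, and let $\kappa$ be an integer bounding the degrees of $Q$ and of the entries of $QA_1$.

\begin{lemma}\label{size}
There is a constant $C_1\ge1$ with the following property. For all $q,T\ge1$, all $x\in B\cap X\cap q^{-1}\Z^m$ and $0\le t\le T$, the entries of
\begin{equation}\label{cleared}
d_T\,\bigl(q^{\kappa+1}Q(x)\bigr)^T\,q^{-t}A_t(x)
\end{equation}
are integers of absolute value at most $(C_1q^{\kappa+1})^T$. Here $d_T$ is given by \emph{(G)} for the lattice spanned by the $f_i$.
\end{lemma}

\begin{proof}
The matrices $E_t=Q^tA_t$ satisfy
\[(t+1)E_{t+1}=Q\,\partial_1E_t-t(\partial_1Q)E_t+E_tE_1 .\]
So their entries are polynomials of degree at most $\kappa t$. If $\|\cdot\|$ is the sum of the absolute values of all coefficients, then
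\[\|E_{t+1}\|\le(2\kappa\|Q\|+\|E_1\|)\,\|E_t\| .\]
By (G) and \eqref{gauss}, $d_TE_t$ has integer coefficients. The lemma follows because \eqref{cleared} equals $(q^{\kappa+1}Q(x))^{T-t}q^{\kappa t}d_TE_t(x)$ and $B$ is bounded.
\end{proof}

Choose $r>0$ so that $U$ contains the closed ball of radius $r$ about each point of $B$. Put
\[K=8n^3(\kappa+1),\qquad R=cq^\eta,\qquad S=rq,\]
where the small constant $c$ will be chosen at the end, independently of $q$. Take $q$ so large that $3\le R\le S/2$.

Suppose that a segment as in Theorem \ref{gap} contains $K$ distinct exceptional points $x_1,\dots,x_K$ of $q^{-1}\Z^m$, with relations $\lambda_1,\dots,\lambda_K$. Parametrize the line $\ell$ through them by $z=x_1+(u/q)e_1$, and regard all functions as functions of $u$. The point $x_j$ becomes an integer $u_j$ with $|u_j|\le R$, and $f$ is holomorphic for $|u|\le S$. The system on $\ell$ is
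\begin{equation}\label{online}
\tilde Q\,y'=\tilde E\,y,\qquad \tilde Q=q^{\kappa+1}Q|_\ell,\quad \tilde E=q^\kappa E_1|_\ell ,
\end{equation}
where $\tilde Q$ and the entries of $\tilde E$ lie in $\Z[u]$.

Let $T$ be a large integer and put
\[D=\Bigl(1-\frac1{2n}\Bigr)KT,\qquad H=(2R)^KC_1q^{\kappa+1}.\]
We let $T\to\infty$ while $q$, the points $x_j$ and the relations $\lambda_j$ stay fixed. Factors written $e^{o(T)}$ may depend on all these data. This is why the sizes of the $\lambda_j$ will play no role.

\begin{lemma}\label{aux}
There is a nonzero row vector $P\in\Z[u]^n$ of degree less than $D$ such that
\begin{enumerate}
\item for each $j$, and each solution $y$ of \eqref{online} near $u_j$ with $\lambda_jy(u_j)=0$, the function $Py$ vanishes to order at least $T$ at $u_j$;
\item the largest absolute value $|P|$ of a coefficient of $P$ is at most $e^{o(T)}H^{2(n-1)T}$.
\end{enumerate}
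\end{lemma}

\begin{proof}
Fix a basis of $\ker\lambda_j$ consisting of $n-1$ integer vectors. It suffices to impose (1) when $y(u_j)=v$ is one of these. The coefficient of $(u-u_j)^t$ in $u^ky(u)$ is
\[\sum_{s=0}^{\min(t,k)}\binom ks\,u_j^{\,k-s}\,q^{-(t-s)}A_{t-s}(x_j)\,v .\]
Clear denominators by Lemma \ref{size}, and note that $(1+R)^k\le(2R)^{KT}$ for $k<D$. Condition (1) becomes a system of $\mu=(n-1)KT$ homogeneous linear equations with integer coefficients bounded by $e^{o(T)}H^T$. The number of unknowns is $nD=\mu+KT/2$. By Siegel's lemma there is a nonzero integer solution bounded by
\[\bigl(nD\,e^{o(T)}H^T\bigr)^{\mu/(nD-\mu)},\]
and the exponent is $2(n-1)$.
\end{proof}

The function $Pf$ has more zeros near the origin than the degree of $P$, and this forces it to be small.

\begin{lemma}\label{small}
$\displaystyle\max_{|u|\le3}|Pf|\le e^{o(T)}\,|P|\,(4R)^{KT}S^{-KT/(2n)}.$
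\end{lemma}

\begin{proof}
Since $\lambda_jf(u_j)=0$, the function $Pf/\prod_j(u-u_j)^T$ is holomorphic for $|u|\le S$. On the boundary circle $|Pf|\le e^{o(T)}|P|S^D$. By the maximum principle, for $|u|\le3$,
\[|Pf|\le e^{o(T)}|P|\,S^D\Bigl(\frac{3+R}{S-R}\Bigr)^{KT}\le e^{o(T)}|P|\,S^{D}\Bigl(\frac{4R}{S}\Bigr)^{KT}.\qedhere\]
\end{proof}

Next we show that $f$ is close to a solution annihilated by $P$. Fix a circle $\Gamma$ centered at $u=0$, of radius between $1$ and $2$, on which $\tilde Q$ has no zeros.

\begin{lemma}\label{near}
There are a point $u_*\in\Gamma$ and a solution $y$ of \eqref{online} near $u_*$ such that $Py=0$ identically and
\[|y(u_*)-f(u_*)|\le e^{o(T)}\bigl(2^{KT}|P|\bigr)^{n-1}\max_{|u|\le3}|Pf| .\]
\end{lemma}

\begin{proof}
Define $P_s\in\Z[u]^n$ by $P_0=P$ and $P_{s+1}=\tilde QP_s'+P_s\tilde E$. Then
\begin{equation}\label{derived}
P_{s+1}y=\tilde Q\,(P_sy)'
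\end{equation}
for every solution $y$. For $s<n$ and $u\in\Gamma$ we have
\begin{equation}\label{bounds}
|P_s(u)|\le e^{o(T)}2^{KT}|P|,\qquad |P_s(u)f(u)|\le e^{o(T)}\max_{|u|\le3}|Pf|,
\end{equation}
the second by \eqref{derived} and Cauchy's inequalities.

Let $\nu$ be the largest integer such that $P_0,\dots,P_{\nu-1}$ are linearly independent over $\Q(u)$, so that $1\le\nu\le n$. Let $\Delta\in\Z[u]$ be a nonzero $\nu\times\nu$ minor of the matrix with these rows. Since $\Delta$ has a nonzero integer coefficient and $\Gamma$ has radius at least $1$, there is a point $u_*\in\Gamma$ with $|\Delta(u_*)|\ge1$. Solve
\[P_s(u_*)\,w=P_s(u_*)f(u_*),\qquad 0\le s<\nu,\]
for a vector $w$ supported on the columns of this minor. By Cramer's rule and \eqref{bounds}, $|w|$ satisfies the bound in the lemma.

Let $y$ be the solution with $y(u_*)=f(u_*)-w$. The vector $P_\nu$ is a combination of $P_0,\dots,P_{\nu-1}$ with coefficients in $\Delta^{-1}\Z[u]$. So by \eqref{derived} the functions $P_0y,\dots,P_{\nu-1}y$ satisfy a homogeneous first order linear system with no pole at $u_*$. They vanish at $u_*$, and therefore vanish identically.
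\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
For $u\in\ell\cap X$, let $N_j(u)\subset\C^n$ be the space of values $y(u)$ of those solutions which satisfy $\lambda_jy(u_j)=0$ after continuation along \emph{every} path in $\ell\cap X$ from $u$ to $u_j$. These spaces are carried to one another by parallel transport. Because $x_j$ is exceptional, $f(u_j)\notin N_j(u_j)$. Now $f$ is a solution on the connected set $\{|u|<S,\ \tilde Q\ne0\}$, so $f(u)\notin N_j(u)$ throughout this set. By compactness there is an $\epsilon>0$, independent of $T$, such that
\begin{equation}\label{far}
\operatorname{dist}\bigl(f(u),N_j(u)\bigr)\ge\epsilon\qquad(u\in\Gamma,\ 1\le j\le K).
\end{equation}

The degree of $P$ is less than $KT$. Hence there is an index $j$ for which
\[P=(u-u_j)^t\bigl(p+O(u-u_j)\bigr),\qquad p\ne0,\quad t<T .\]
By Lemma \ref{aux}(1) the row vector $p$ annihilates $\ker\lambda_j$, so it is a nonzero multiple of $\lambda_j$. Let $y$ be the solution of Lemma \ref{near}. The identity $Py=0$ persists under continuation along any path to $u_j$, where it gives $p\,y(u_j)=0$. Thus $y(u_*)\in N_j(u_*)$.

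Combining \eqref{far} with Lemmas \ref{aux}, \ref{small} and \ref{near}, we obtain
\[\epsilon\le e^{o(T)}\Bigl(2^{K(n-1)}H^{2n(n-1)}(4R)^KS^{-K/(2n)}\Bigr)^T .\]
Letting $T\to\infty$ shows that the expression in parentheses is at least $1$. Taking $K$-th roots,
\begin{align*}
(rq)^{1/(2n)}&\le2^{n-1}\,4R\,(2R)^{2n(n-1)}\,(C_1q^{\kappa+1})^{2n(n-1)/K}\\
&\le C_2\,R^{2n^2}q^{1/(4n)}=C_2\,c^{2n^2}q^{1/(2n)},
\end{align*}
where $C_2$ depends only on $n$ and $C_1$. This is a contradiction if $c$ is chosen with $C_2c^{2n^2}<r^{1/(2n)}$.
\end{proof}

\section{Relations at rational points}

\subsection{The lifting theorem}

Let $\Omega\subset\R^m$ be open. We say that a property holds at \emph{almost all rational points} of $\Omega$ if, for every compact $B\subset\Omega$, there is an $\eta>0$ such that it fails at only $O(q^{m-\eta})$ points of $B\cap q^{-1}\Z^m$ as the integer $q$ tends to infinity. This may be checked locally on $\Omega$. If $\Omega$ is nonempty, bounded and convex, it implies that the proportion of points of $\Omega\cap q^{-1}\Z^m$ with the property tends to $1$.

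\begin{theorem}\label{main}
Let $g_1,\dots,g_k$ be holomorphic functions of $G$-type on $U$, and let $\delta\ge1$. The following holds at almost all rational points $x$ of $U\cap\R^m$. If $\Phi\in\Q[w_1,\dots,w_k]$ has degree at most $\delta$ and
\[\Phi(g_1(x),\dots,g_k(x))=0,\]
then there is a polynomial $\Psi\in\Q[z,w]$, of degree at most $\delta$ in $w$, such that $\Psi(x,w)=\Phi(w)$ and
\[\Psi(z,g_1(z),\dots,g_k(z))=0\quad\text{for all }z\in U.\]
\end{theorem}

We first treat linear independence.

\begin{proposition}\label{linear}
If finitely many holomorphic functions of $G$-type on $U$ are linearly independent over $\Q(z)$, then their values are linearly independent over $\Q$ at almost all rational points of $U\cap\R^m$.
\end{proposition}

\begin{proof}
By Theorem \ref{closure}(1) the functions and their derivatives span a module of $G$-type. After adjoining some derivatives we may assume that the functions form a basis $f$ of it. We use the notation of Section \ref{gapsec}.

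First we arrange that most lines see all the monodromy. A change of coordinates in $GL_m(\Z)$ preserves (G), (R) and $q^{-1}\Z^m$. So we may assume that the square-free part of $Q$ has degree in $z_1$ equal to its total degree. Let $h_1(z_2,\dots,z_m)\neq0$ be its discriminant in $z_1$, with $h_1=1$ if $Q$ is constant. For a line $\ell$ on which $h_1\ne0$, the map
\begin{equation}\label{zariski}
\pi_1(\ell\cap X)\to\pi_1(X)
\end{equation}
is onto, by the usual argument of Zariski. Indeed, every loop in $X$ can be moved into $X\cap\{h_1\ne0\}$. This set fibers over $\{h_1\ne0\}\subset\C^{m-1}$ with fiber $\ell\cap X$. Taking $z_1$ very large gives a continuous section, which extends to a map from the contractible space $\C^{m-1}$ to $X$.

Next we show that few points admit a relation valid on every branch. By (R), the continuations of $f$ along all paths in $X$ span an algebraic subbundle of $X\times\C^n$. Since $X$ is affine, this subbundle is spanned at every point by the columns of a matrix $Z$ with entries in $\C[z]$. Write $Z=\sum_i\beta_iZ_i$, where the $\beta_i\in\C$ are linearly independent over $\Q$ and the $Z_i$ have entries in $\Q[z]$. The block matrix $(Z_1\ Z_2\ \cdots)$ has rank $n$. Otherwise a nonzero row vector over $\Q(z)$ would annihilate $Z$, and hence $f$. Let $h_2$ be a nonzero $n\times n$ minor of the block matrix.

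Now let $x\in B$ be rational with $(Qh_1h_2)(x)\ne0$, and suppose that $\lambda f(x)=0$ for some nonzero $\lambda\in\Q^n$. The rational vectors $\lambda Z_i(x)$ are not all zero, so $\lambda Z(x)\ne0$. Hence $\lambda y(x)\neq0$ for some continuation $y$ of $f$. By the surjectivity of \eqref{zariski}, $x$ is exceptional.

The set $B\cap q^{-1}\Z^m$ is covered by $O(q^{m-1})$ lines. By Theorem \ref{gap} each contains $O(q^{1-\eta})$ exceptional points of this set, uniformly in the line. The hypersurface $Qh_1h_2=0$ contains only $O(q^{m-1})$ points of the set, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The monomials $g^\alpha$ with $|\alpha|\le\delta$ are of $G$-type. Choose a maximal subfamily $(g^\beta)_{\beta\in I}$ that is linearly independent over $\Q(z)$. There is a nonzero $h\in\Q[z]$ such that each remaining monomial occurs in a relation
\[\Psi_\alpha(z,g(z))=0,\qquad \Psi_\alpha=h\,w^\alpha-\sum_{\beta\in I}b_{\alpha\beta}\,w^\beta,\quad b_{\alpha\beta}\in\Q[z].\]
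At almost all rational $x$ we have $h(x)\ne0$, and by Proposition \ref{linear} the numbers $g^\beta(x)$, $\beta\in I$, are linearly independent over $\Q$. Given a relation $\Phi$ at such a point, subtract a rational combination of the $\Psi_\alpha(x,w)$ so as to remove the monomials outside $I$. What remains is a relation among the $g^\beta(x)$, so it is zero. The same combination of the $\Psi_\alpha$ is the required $\Psi$.
\end{proof}

\subsection{First consequences}

Call complex numbers \emph{independent up to degree $\delta$} if they satisfy no nonzero polynomial of degree at most $\delta$ with coefficients in any number field of degree at most $\delta$.

\begin{corollary}\label{indep}
Let $g_1,\dots,g_k$ be holomorphic, of $G$-type and algebraically independent over $\Q(z)$. For each $\delta$, their values are independent up to degree $\delta$ at almost all rational points. If the functions are algebraically independent over $\C(z)$, the same is true with $\pi$ added to the list.
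\end{corollary}

\begin{proof}
The norm of a nonzero relation over a number field of degree at most $\delta$ is a nonzero rational relation of degree at most $\delta^2$. Apply Theorem \ref{main}. For the last statement, the constant $\pi$ is of $G$-type and is transcendental over $\Q(z)$.
\end{proof}

\begin{example}
Let $g$ be a local root of an irreducible polynomial $\Phi\in\Q(z)[w]$ of degree $n$. Proposition \ref{linear}, applied to $1,g,\dots,g^{n-1}$, says that $\Phi(x,w)$ is irreducible at almost all rational $x$ in the domain of $g$. This is Hilbert's theorem.
\end{example}

\begin{example}
By Theorem \ref{closure}(4), any branch of a transcendental $G$-function is irrational at almost all rational points of an interval on which it is analytic. In particular, for fixed $s\ge2$, the proportion of irrational numbers among
\[\Li_s(1/q),\ \Li_s(2/q),\ \dots,\ \Li_s((q-1)/q)\]
tends to $1$ as $q\to\infty$.
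\end{example}

\begin{example}
By Theorem \ref{closure}(5), in a one-parameter family the periods of almost every rational fiber satisfy no rational relations of degree at most $\delta$ other than those of the family. Take the Legendre family of elliptic curves. Its monodromy is Zariski dense in $SL_2$, and the determinant of its period matrix is $2\pi i$ times a nonzero element of $\Q(z)$. A functional relation over $\Q[z]$, specialized at a general rational point, therefore vanishes on all matrices with a certain transcendental determinant. Applying automorphisms of $\C$, we see that it is zero. So the two periods and two quasi-periods are independent up to degree $\delta$ at almost all rational values of the parameter, as Grothendieck's period conjecture predicts.
\end{example}

\section{Tetrahedra and triangulated three-manifolds}\label{appl}

\subsection{The volume of a chain}

Let $Y$ be a finite connected simplicial complex which is a union of tetrahedra, for instance a triangulated closed three-manifold. Let $\rho:\pi_1(Y)\to SO(4)$ be a representation with algebraic matrix entries. Such representations occur in every component of the representation variety. Choose a lift of each vertex $v$ to the universal cover, assign to it a vector $z_v\in\R^4$, and extend the assignment $\rho$-equivariantly. Let $\Omega$ be the set of $z=(z_v)$ for which the four vectors of every lifted tetrahedron are linearly independent. It is the complement of a hypersurface.

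For $z\in\Omega$ the rays through these vectors span spherical tetrahedra. When $Y$ is a manifold their edge lengths $l_e$ form a flat labelling in the sense of \cite[\S6.1]{tw}. Write $\theta_{e,\tau}$ for the interior angle of $\tau$ at $e$. For an oriented tetrahedron $\tau$ let $s(\tau)$ be the sign of the determinant of its four vectors. For a chain $\xi=\sum\xi_\tau\tau\in C_3(Y;\C)$ define
\[V(\xi)=\sum_\tau\xi_\tau\,s(\tau)\vol(\tau),\qquad \omega_e(\xi)=\sum_{\tau\supset e}\xi_\tau\,s(\tau)\,\theta_{e,\tau}.\]
We work on a small complex ball $U$ about a point of $\Omega$, where these functions are of $G$-type by Corollary \ref{volG}. Schl\"afli's formula reads
\begin{equation}\label{schlafli}
2\,dV(\xi)=\sum_el_e\,d\omega_e(\xi).
\end{equation}

Fix an edge $e=[a,b]$ and lift its star. The vertices of the star are distinct in $Y$, so the corresponding vectors can be varied independently. We denote them again by $z_v$. Let $p_v$ be the projection of $z_v$ to the oriented plane orthogonal to $z_a,z_b$, and let $\alpha_v$ be its polar angle. For $\tau=[a,b,v,w]$ we have $s(\tau)\theta_{e,\tau}=\alpha_w-\alpha_v$ modulo $2\pi$. Hence
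\begin{equation}\label{defect}
\omega_e(\xi)=\sum_v(\partial\xi)_{[a,b,v]}\,\alpha_v+\text{constant}.
\end{equation}
It follows that all the $\omega_e(\xi)$ are constant if and only if $\partial\xi=0$. In that case $V(\xi)$ is constant on $U$, by \eqref{schlafli}.

\subsection{Independence of the functions}

Let $F$ be the field of meromorphic functions on $U$ that are algebraic over $\C(z)$, and let $F'$ be the field generated over $F$ by all the lengths and angles.

\begin{lemma}\label{functional}
\begin{enumerate}
\item The six lengths and six angles of any one tetrahedron are algebraically independent over $F$.
\item If $\partial\xi_1,\dots,\partial\xi_k$ are linearly independent, then $V(\xi_1),\dots,V(\xi_k)$ are algebraically independent over $F'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cL_e$ be the $\C$-span of $l_e$ and the angles at $e$, modulo constants. With the notation above, put $G_e=(z_a\cdot z_a)(z_b\cdot z_b)-(z_a\cdot z_b)^2$. Then
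\[\cot l_e=\frac{z_a\cdot z_b}{\sqrt{G_e}},\qquad \cot\theta_{e,\tau}=\pm\frac{(p_v\cdot p_w)\sqrt{G_e}}{\det(z_a,z_b,z_v,z_w)} .\]
So the differential of an element of $\cL_e$ is $\sqrt{G_e}$ times a rational one-form. If $e'\ne e$, then one vertex of $e$, say $b$, is not in $e'$. As a function of $z_b$ the product $G_eG_{e'}$ is a quadratic form of rank three, so it is not a square. The functions $\sqrt{G_e}$ are therefore linearly independent over $\C(z)$, and the sum $\cL=\sum_e\cL_e$ is direct.

Moving $z_b$ in the plane spanned by $z_a,z_b$ changes $l_e$ and none of the angles at $e$. Thus $l_e$ is not in the span of these angles in $\cL_e$. Each angle is nonconstant. Finally, lengths and angles are multiples of logarithms of algebraic functions. By Theorem \ref{facts}(2),(3), functions representing a basis of $\cL$ are algebraically independent over $F$. These observations prove (1).

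They also show that each linear form $\phi$ on $\cL$ defines an $F$-derivation $D_\phi$ of $F'$, with $D_\phi g=\phi(g)$ for every length or angle $g$. These derivations commute with each other and with the partial derivatives in $z$, as one checks on generators. Suppose that $V(\xi)\in F'$. Applying $D_\phi$ to \eqref{schlafli} and integrating gives
\[2D_\phi V(\xi)=\sum_e\phi(l_e)\,\omega_e(\xi)+\text{constant}.\]
Hence $2D_\psi D_\phi V(\xi)=\sum_e\phi(l_e)\psi(\omega_e(\xi))$, and this must be symmetric in $\phi$ and $\psi$. Take both forms to vanish on all summands but $\cL_e$. The symmetry then says that $\omega_e(\xi)$ is a multiple of $l_e$ in $\cL_e$. Since it lies in the span of the angles, it is zero in $\cL_e$. This holds for every $e$, so $\partial\xi=0$ by \eqref{defect}.

Thus no nontrivial linear combination of the $V(\xi_i)$ lies in $F'$. Their derivatives do lie in $F'$, so (2) follows from Theorem \ref{facts}(2).
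\end{proof}

\subsection{Independence of the values}

\begin{theorem}\label{tetra}
Fix $\delta\ge1$. For almost all rational Gram matrices of spherical tetrahedra, the six edge lengths, the six dihedral angles, the volume and $\pi$ are independent up to degree $\delta$. In every positive dimension, for almost all rational Gram matrices of spherical simplices, the volume and $\pi$ are independent up to degree $\delta$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{functional} with $Y$ a single tetrahedron. The entries of the Gram matrix lie in $F$ and fill out an open set. So the thirteen functions are algebraically independent over the field of complex rational functions of these entries. The first statement follows from Corollaries \ref{volG} and \ref{indep}.

For the second it suffices to show that the volume is not an algebraic function of the Gram matrix. A nonzero polynomial relation would hold on the whole convex set of Gram matrices. Divide it by the largest possible power of one off-diagonal entry, set that entry to zero, and repeat until only $\cos l_{12}$ remains. The relation stays nonzero. But the volume has become a positive multiple of $l_{12}$, which is not algebraic in $\cos l_{12}$.
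\end{proof}

In particular, for almost all rational Gram matrices neither $\vol(\tau)$ nor the expression $\sum l_e(\pi-\theta_e)\pm2\vol(\tau)$ occurring in the phase of \cite{tw6j} lies in $\Q+\pi^2\Q$.

\begin{theorem}\label{manifold}
Let $Y$ and $\rho$ be as above, and let $W\subset\R$ be a finite-dimensional $\Q$-vector space. At almost all rational points of $\Omega$, every chain $\xi\in C_3(Y;\Q)$ with $V(\xi)\in W$ is a cycle.
\end{theorem}

\begin{proof}
The statement is local, so we work on $U$. Enlarge $W$ to contain the constants $V(\xi)$ for all rational cycles $\xi$, and let $w_1,\dots,w_s$ be a basis of it. Let $\xi_1,\dots,\xi_k$ be a basis of the rational chains modulo cycles. By Lemma \ref{functional}(2), the functions $w_1,\dots,w_s,V(\xi_1),\dots,V(\xi_k)$ are linearly independent over $\Q(z)$. Now apply Proposition \ref{linear}.
\end{proof}

If $Y$ is a closed oriented three-manifold, its cycles are the multiples of the fundamental class. The number $V([Y])$ is the signed sum of volumes which is compared with Chern--Simons invariants in \cite[\S8.2]{tw}. Taking $W=\pi^2\Q$, we see that at almost all rational points only multiples of this sum can be rational multiples of the volume of $S^3$.

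\section{Configurations in the sphere $S^3$}\label{sphere}

Let $Y$ be the three-skeleton of a simplex with $N\ge5$ vertices, and let $\rho$ be trivial. For $N=5$ this is the triangulation of $S^3$ used in \cite[\S7]{tw}. A rational point of $\Omega$ gives $N$ points of $S^3$ on rational rays, and these span $\binom N4$ tetrahedra. Any five of the points define a piecewise geodesic map from the boundary of a four-simplex to $S^3$. Its degree gives the five-term identity
\begin{equation}\label{five}
\sum_{i=0}^4(-1)^i\,V([v_0,\dots,\hat v_i,\dots,v_4])=2\pi^2\deg .
\end{equation}
These identities express the invariance of the total volume, modulo $2\pi^2\Z$, under the $2$-$3$ and $1$-$4$ moves.

The three-cycles of $Y$ are spanned by boundaries of four-simplices, and the space of chains modulo cycles has dimension $\binom{N-1}3$. Theorem \ref{manifold} with $W=\pi^2\Q$ therefore gives the following.

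\begin{corollary}
At almost all rational points of $\Omega$, every $\Q$-linear relation among $\pi^2$ and the $\binom N4$ volumes is a combination of the identities \eqref{five}. These numbers span a $\Q$-vector space of dimension exactly
\[\binom{N-1}3+1 .\]
\end{corollary}

\section{Remarks on the exceptional points}

\subsection{Their number}

The bound $O(q^{m-\eta})$ cannot be replaced in general by $O(q^{\epsilon})$ for every $\epsilon>0$, even when $m=1$. If $q$ is a square, $\sqrt z$ is rational at a positive multiple of $q^{1/2}$ points with denominator $q$ in $[1,2]$. We have not tried to optimize the exponent $\eta=1/(8n^3)$.

\subsection{Transcendence}

The exceptional set depends on $\delta$, and the proof does not decide whether a given point belongs to it. So Corollary \ref{indep} excludes algebraic values of any fixed degree at almost all points, but it does not produce a transcendental value.

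\subsection{Rational lengths and angles}

Our rationality hypothesis is on the Gram matrix or on the vertices. The tetrahedra in the Turaev--Viro sum at a finite level have lengths in $\pi\Q$, and those in the question of Cheeger and Simons \cite{cs} have angles in $\pi\Q$. Their Gram matrices have algebraic entries of unbounded degree, and Theorem \ref{main} does not apply to them. Nor does it say anything about the arithmetic of the constant $V([Y])$ itself.

\end{document}
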